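\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title{\textbf{Gradient-free curvature estimates for the graphical scalar curvature equation in the optimal dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a graph of constant positive scalar curvature over a ball in $\R^n$ satisfies an interior curvature estimate depending only on the radius when $n\le8$, and that this fails when $n\ge9$. As a consequence, the Plateau problem for small constant scalar curvature, with boundary on a uniformly convex body, has a smooth embedded solution up to dimension seven. This dimension is also optimal. The proof combines a tilt estimate, the exclusion of edges, and a Simons-type inequality that requires no monotonicity formula.
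\end{abstract}

\section{Introduction}

Let $M$ be the graph of a function $u$ over a domain in $\R^n$. Denote by $A$, $\kappa$ and $H$ its second fundamental form, principal curvatures and mean curvature for the downward normal. This paper concerns the equation
\begin{equation}\label{eq}
 \sigma_2(\kappa)=\frac{H^2-|A|^2}{2}=c,\qquad H>0,
\end{equation}
where $c>0$ is constant. The scalar curvature of $M$ is $2c$, and the sign of $H$ selects the admissible branch $\kappa\in\Gamma_2$.

Interior estimates fail for $\sigma_k$ when $k\ge3$ \cite{Urbas}. For $\sigma_2(D^2u)=1$ they were proved by Warren and Yuan \cite{WY} in dimension three, by Shankar and Yuan \cite{SY} in dimension four, and by Li and Wu \cite{LW} in general. For \eqref{eq}, the convex case is due to Guan and Qiu \cite{GQ}, dimension three to Qiu \cite{Qiu}, and dimension four, given a modulus of continuity for $Du$, to Fan and Shankar \cite{FS}. Qiu and Yan \cite{QY} then bounded the curvature in every dimension in terms of $\|u\|_{C^1}$. By Korevaar's gradient estimate \cite{Kor}, a height bound is enough. These estimates give no information when the graphs become vertical, which is how non-graphical hypersurfaces arise as limits of graphs.

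For minimal graphs, the question of whether the dependence on the gradient can be removed is the local form of the Bernstein problem. It can be removed for $n=2$ by Heinz \cite{Heinz}, for $n\le5$ by Schoen, Simon and Yau \cite{SSY}, and for $n\le7$ by Simon \cite{Simon}, who used the theorem of Simons \cite{Simons} on stable cones. It cannot be removed for $n\ge8$, by Bombieri, De Giorgi and Giusti \cite{BDG}. We answer the same question for scalar curvature in every dimension.

\begin{theorem}\label{thm:main}
Let $2\le n\le8$ and $R>0$. If $u\in C^\infty(B_R)$ solves \eqref{eq} with $c=1$, then
\begin{equation}\label{main}
 |\kappa[u](0)|\le C(R).
\end{equation}
\end{theorem}

No bound on $u$ or $Du$ is assumed. The estimate therefore survives vertical limits, and it applies to the Plateau problem. For constant Gauss curvature this problem was solved by Guan and Spruck \cite{GS} and by Trudinger and Wang \cite{TW}, using local convexity. The solutions below need not be graphs or locally convex.

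\begin{theorem}\label{thm:plateau}
Let $2\le n\le7$, and let $D\subset\R^{n+1}$ be a smooth, bounded, uniformly convex domain. There is $c_0(D)>0$ with the following property. For every $c\in(0,c_0)$ and every smoothly bounded open set $\Sigma_0\subset\partial D$, there is an open set $\Omega\subset D$ such that $\Sigma=\partial\Omega\cap D$ is a smooth embedded hypersurface satisfying \eqref{eq} for the outer normal, and
\[
 \overline\Omega\cap\partial D=\overline{\Sigma_0},\qquad
 \overline\Sigma\cap\partial D=\partial\Sigma_0 .
\]
\end{theorem}

\begin{theorem}\label{thm:sharp}
Theorem~\ref{thm:plateau} is false for $n=8$ and the unit ball. For every $n\ge9$ and every sufficiently small $R$, the estimate \eqref{main} is false.
\end{theorem}

\begin{remark}
In all dimensions $n\ge3$ the proof gives a gradient-free local bound for $\int_M|A|^{3+2/n}$; see Proposition~\ref{prop:Lp}. Our constants come from compactness and are not explicit. We do not study regularity at the boundary in Theorem~\ref{thm:plateau}. The argument uses $c>0$, and it does not settle the Bernstein problem for entire scalar-flat graphs.
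\end{remark}

Equation \eqref{eq} is variational \cite{Reilly}, and graphs are stable. Two difficulties prevent a direct use of the minimal surface arguments.

The first is degeneracy. Every cylinder over a convex plane curve has $\sigma_2=0$, and the potential in the stability inequality vanishes on it. Stability alone thus does not stop a sequence of solutions from forming an edge. We prove a pointwise tilt estimate near such cylinders. The use of the tilt follows Schoen and Simon \cite{SS}, and the use of De Giorgi iteration follows Bellettini \cite{Bel}. The iteration needs a Sobolev inequality for the measure $H\,d\HH^n$, which we obtain by slicing with two-planes. Together with the theorem of Qiu and Yan, the tilt estimate shows that almost every edge point is a cusp. The thickness of a cusp is superharmonic, and Dahlberg's theorem \cite{Dah} excludes this. An integral Pogorelov estimate then bounds $\int H^{3+2/n}$. It uses the division into good and bad directions from \cite{QY}, and it treats the blow-up set by a maximum principle, as in White \cite{White}. We deduce that the limit is vertical near each singular point, which removes one dimension as in De Giorgi \cite{DG}.

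The second difficulty is to reach the critical dimension. Barbosa and do Carmo \cite{BdC} showed that scalar-flat cones with smooth link and nowhere vanishing $\sigma_3$ are unstable up to dimension seven, and that stable ones exist in dimension eight. However, the Newton tensor $T=HI-A$ can have an eigenvalue larger than $H$, and we know of no monotonicity formula that would produce tangent cones. We avoid cones altogether. We combine stability and the Simons identity with the divergence identity for the tensor
\[
 H^2T+\tfrac54HTA .
\]
In dimension seven this combination controls the scale-invariant integral $\int H^3|x|^{-4}$. For minimal hypersurfaces, Hong, Li and Wang \cite{HLW} recently reached the critical dimension with divergence identities weighted by a Green function.

Section~\ref{sec:pre} collects the basic identities and mass bounds. Section~\ref{sec:tilt} proves the tilt estimate. Section~\ref{sec:sing} studies the singular set of a limit of solutions in any dimension. Section~\ref{sec:simons} proves the Simons-type inequality and Theorem~\ref{thm:main}. Section~\ref{sec:plateau} proves Theorems~\ref{thm:plateau} and~\ref{thm:sharp}.

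\section{Preliminaries}\label{sec:pre}

In Sections~\ref{sec:pre}--\ref{sec:simons}, $n\ge3$ and $0<c\le1$. Set
\[
 v=(1+|Du|^2)^{-1/2},\qquad \nu=v\,(Du,-1),\qquad A=\nabla\nu,\qquad T=HI-A .
\]
In a principal frame $\{e_i\}$ with $\kappa_1\ge\dots\ge\kappa_n$, write
\[
 T_i=H-\kappa_i,\quad t_i=\frac{\kappa_i}H,\quad Q=\sum_iT_i\kappa_i^2,\quad
 \Delta_Tf=\sum_iT_if_{ii},\quad \langle\xi,\xi'\rangle_T=\sum_iT_i\xi_i\xi'_i .
\]
We regard $T$ as a matrix on $\R^{n+1}$ with $T\nu=0$. For a subspace $F$, $\Pi_F$ is the orthogonal projection onto $F$, and $\xi_F=\Pi_F\xi$.

From $H^2=|A|^2+2c$ we get $|A|\le H$ and
\begin{equation}\label{alg}
 -\frac{n-2}n\le t_i\le1,\qquad
 2HT_i=T_i^2+\sum_{j\ne i}\kappa_j^2+2c,\qquad
 T_i\ge\frac H4\quad(i\ge2).
\end{equation}
Thus $4T/H$ dominates the projection onto an $(n-1)$-plane orthogonal to $\nu$. Hence
\begin{equation}\label{proj}
 4T:\Pi_F\ge H\quad(\dim F=3),\qquad
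 4T:\Pi_E\ge H|\nu_{E^\perp}|^2\quad(\dim E=2).
\end{equation}
The Gauss and Codazzi equations give $\dv T=\dv(TA)=0$ and
\begin{equation}\label{ident}
\begin{gathered}
 \Delta_T\eta=T:D^2\eta-2c\,D\eta\cdot\nu,\qquad \Delta_T\nu=-Q\nu,\\
 \Delta_TH=|\nabla A|^2-|\nabla H|^2+2c|A|^2-HQ,
\end{gathered}
\end{equation}
where $\eta$ is any ambient function; compare \cite[Section 4.1]{QY}. Since $v>0$ and $\Delta_Tv=-Qv$, every compactly supported Lipschitz function $\phi$ satisfies
\begin{equation}\label{stab}
 \int Q\phi^2\le\int|\nabla\phi|_T^2 .
\end{equation}

By a \emph{piece} in an open set $U\subset\R^{n+1}$ we mean a union of components of $M\cap U$, where $M$ solves \eqref{eq} over a domain containing the vertical projection of $U$. Pieces are preserved by translations and by dilations with factor at least one.

\begin{theorem}[Qiu--Yan]\label{thm:QY}
Let $N$ be a piece in $B_r(X)$ with $X\in N$. If $|\nu\cdot e|\ge\delta>0$ on $N$ for some unit vector $e$, then $H(X)\le C(n,c,r,\delta)$.
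\end{theorem}

Indeed, near $X$ the piece is a graph of controlled size and slope over $e^\perp$. Theorem 1.1 of \cite{QY} is stated for $c=1$ on a fixed ball. Its proof covers all $c\in(0,1]$, and hence small balls, because Theorem 3.1 there allows arbitrary constants and Theorem 4.5 allows arbitrary domains.

The next lemma is the homogeneous form of \cite[Proposition 4.1]{QY}, which rests on an argument of \cite{SY}. Set
\[
 b=\log H,\qquad \mathcal B=\frac{|\nabla A|^2-|\nabla H|^2}{H},\qquad
 k_n(t)=\frac{2(n+1)+2(n-3)t}{n+1-4t+2nt^2}.
\]

\begin{lemma}\label{lem:kato}
We have $\mathcal B\ge\sum_ik_n(t_i)T_ib_i^2$. Moreover, $k_n(t_i)\ge4/n$ always, and $k_n(t_i)\ge4/3$ if $t_i\ge-1/4$.
\end{lemma}

\begin{proof}
Put $s_i=1-t_i$, so that $\sum s_i=n-1$ and $\sum s_i^2\le n-1$. Write $h_{ijp}$ for the components of $\nabla A$. Differentiating \eqref{eq} gives $H_p=\sum_i(1-as_i)h_{iip}$ for every $a\in\R$. By Cauchy--Schwarz,
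\[
 3H_p^2\le\Bigl(h_{ppp}^2+3\sum_{i\ne p}h_{iip}^2\Bigr)
 \bigl[n+2-2a(n-1+2s_p)+a^2(n-1+2s_p^2)\bigr].
\]
The minimum of the bracket over $a$ is $3/(1+s_pk_n(t_p))$. Summing over $p$ proves the first claim. The two lower bounds are equivalent to $(nt+n-2)(n+1-4t)\ge0$ and $(1-t)(n+1+4nt)\ge0$.
\end{proof}

By \eqref{ident}, $\Delta_Tb\ge\mathcal B-|\nabla b|_T^2-Q$. Multiply by $\phi^2$, integrate, and use \eqref{stab}. For $0\le\eps\le1$ and $\ell=\nabla\log\phi$, this gives
\begin{equation}\label{master}
 \int\phi^2\Bigl[\eps Q+(1-\eps)\bigl(\mathcal B-|\nabla b|_T^2+2\langle\ell,\nabla b\rangle_T\bigr)-|\ell|_T^2\Bigr]\le0 .
\end{equation}

\begin{lemma}\label{lem:mass}
If $N$ is a piece in $B_{4r}$ and $r\le1$, then
\[
 \HH^n(N\cap B_{2r})\le Cr^n,\qquad
 \int_{N\cap B_r}H\le\frac Cr\,\HH^n(N\cap B_{2r}).
\]
\end{lemma}

\begin{proof}
Extend $\nu$ and $H$ to be independent of the height. Then $\dv\nu=H$ and $\dv(H\nu-D_\nu\nu)=2c$ in $\R^{n+1}$. Let $G\subset B_{4r}$ be open, with relative boundary a piece $N'$ and outer normal $\pm\nu$. For compactly supported $\phi$, the divergence theorem gives
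\begin{align}
 \pm\int_{N'}\phi&=\int_G(H\phi+\phi_\nu),\label{div1}\\
 \pm\int_{N'}(H\phi+\phi_\nu)&=\int_G\bigl(2c\phi+2H\phi_\nu+D^2\phi(\nu,\nu)\bigr).\label{div2}
\end{align}
For the subgraph the sign is negative, and \eqref{div1} gives the area bound.

Next work in $B_{2r}$. Let $N'$ be a component of $N\cap B_{2r}$, and let $G$ be the smaller of its two sides. The relative isoperimetric inequality gives $|G|\le Cr\HH^n(N')$. Let $\zeta$ be a cutoff between $B_r$ and $B_{2r}$. Then \eqref{div1} gives $\int_GH\zeta\le C\HH^n(N')$. Apply \eqref{div2} with $\phi=\zeta^2$, and sum over the components.
\end{proof}

\section{The tilt estimate}\label{sec:tilt}

\subsection{The slicing inequality}

Let $E$ be an oriented two-plane, let $P=E^\perp$, and let $\pi$ be the projection onto $P$. The \emph{fibers} of a piece $N$ are the plane curves $N\cap\pi^{-1}(x')$. Write $\nu_E=(\nu_1,\nu_2)$, let $\theta$ be its polar angle, and set
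\[
 \tau=(-\nu_2,\nu_1)\in E,\qquad \omega=\nu_1d\nu_2-\nu_2d\nu_1=|\tau|^2d\theta .
\]
The vector $\tau$ orients the fibers, $|\tau|$ is the Jacobian of $\pi|_N$, and $\omega(\tau)=A(\tau,\tau)$. For a compactly supported Lipschitz one-form $\gamma$, let $F_\gamma(x')$ be its integral over the fiber. The coarea formula and Stokes' theorem give
\begin{equation}\label{BV}
 \int_PF_\gamma=\int_N\gamma(\tau),\qquad \int_P|DF_\gamma|\le C\int_N|d\gamma| .
\end{equation}
For the second formula, note that $\int_PF_\gamma\,d\alpha=\pm\int_Nd\gamma\wedge\pi^*\alpha$ for every $(n-2)$-form $\alpha$ on $P$.

\begin{lemma}\label{lem:sob}
Let $\chi\ge0$ be Lipschitz with compact support in $N$. Suppose that the projection of $\{\chi>0\}$ onto every $(n-1)$-plane has measure at most $m$. Then
\[
 \int H\chi\le Cm^{\frac1{n-1}}\int\sqrt H\,\bigl(|\nabla\chi|_T+\sqrt Q\,\chi\bigr).
\]
\end{lemma}

\begin{proof}
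By \eqref{alg}, $|\xi\wedge d\nu_a|^2\le C\sum_{i\ne j}\xi_i^2\kappa_j^2\le CH|\xi|_T^2$. Also $|\nabla\nu_a|_T^2\le Q$. Hence $|d(\chi\omega)|$ is bounded by a multiple of the integrand on the right. The Sobolev and H\"older inequalities on $P$ give
\[
 \int\chi A(\tau,\tau)\le\int_P|F_{\chi\omega}|\le Cm^{\frac1{n-1}}\int|d(\chi\omega)| .
\]
Now sum over the coordinate two-planes, for which $\sum\tau\otimes\tau=I-\nu\otimes\nu$.
\end{proof}

\subsection{The De Giorgi iteration}

\begin{proposition}\label{prop:tilt}
For $0<\delta\le\delta_0(n)$ there is $\eps(n,\delta)>0$ with the following property. Let $\mathcal K$ be a closed convex cone in a two-plane $E$, and put $g=\operatorname{dist}(\nu,\mathcal K)$. If $N$ is a piece in $B_1$ and
\[
 \int_{N\cap\{g>\delta\}}(1+H)\le\eps,
\]
then $g\le2\delta$ on $N\cap B_{1/2}$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We claim that the third largest of the numbers $q_i=T_i\kappa_i^2$ is at least $c_1Q-CH$, where $c_1=c_1(n)>0$.

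Put $\Lambda^2=\sum_{i\ge2}\kappa_i^2$. By \eqref{alg}, $q_1$ and $Q$ are both comparable to $H(\Lambda^2+c)$, and $q_i\ge H\kappa_i^2/4$ for $i\ge2$. The claim is trivial if $\Lambda^2\le2c$. Otherwise it suffices to show that two of $|\kappa_2|,\dots,|\kappa_n|$ exceed $a\Lambda$, for a small $a=a(n)$. Suppose that only one does. Since $T_1=\sum_{i\ge2}\kappa_i>0$, that curvature is positive, and so $\kappa_1,T_1\ge(1-Ca)\Lambda$. Then
\[
 c=\kappa_1T_1+\sigma_2(\kappa_2,\dots,\kappa_n)\ge(1-Ca)\Lambda^2,
\]
which contradicts $\Lambda^2>2c$.

\emph{Step 2.} The function $g$ is locally $C^{1,1}$ on $\{g>0\}$. At each point of this set it is touched from below by
\[
 \tilde g(\nu)=\bigl(|\nu_P|^2+(\nu\cdot e)^2\bigr)^{1/2}
\]
for some $e\in E$, where $P=E^\perp$. The function $\tilde g$ is homogeneous of degree one, and $D^2\tilde g\ge\tilde g^{-1}\Pi_{P\cap\nu^\perp}$. The space $P\cap\nu^\perp$ has codimension at most two in the tangent space. Thus \eqref{ident} and Step 1 give
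\[
 \Delta_Tg+Qg\ge\sum_iq_i\,|\Pi_{P\cap\nu^\perp}e_i|^2\ge c_1Q-CH
\]
almost everywhere on $\{g>0\}$. For $0<k\le c_1/2$, insert $\phi=(g-k)_+\zeta$ in \eqref{stab} and integrate by parts. We obtain
\begin{equation}\label{cacc}
 \int(g-k)_+Q\zeta^2\le C\int_{\{g>k\}}H\bigl(\zeta^2+|\nabla\zeta|^2\bigr).
\end{equation}

\emph{Step 3.} Take $\delta_0=c_1/4$. From now on $C=C(n,\delta)$. Set
\[
 G_i=N\cap B_{(1+2^{-i})/2}\cap\{g>(2-2^{-i})\delta\},\qquad m_i=\int_{G_i}(1+H).
\]
Choose cutoffs $\chi_i(X,\nu)$ that equal one on $G_{i+1}$ and have compact support in $G_i$, with
\[
 |\nabla\chi_i|\le C^{i+1}(1+H),\qquad |\nabla\chi_i|_T^2\le C^{i+1}(H+Q).
\]
By \eqref{cacc}, $\int_{G_{i+1}}Q\le C^{i+1}m_i$.

Consider the projection $\pi$ onto any $(n-1)$-plane, and a regular fiber that meets $G_{i+1}$. Either $\chi_i$ varies from one to zero along it, or it contains a closed curve inside $G_i$, on which $\int|d\theta|\ge2\pi$. By the coarea formula,
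\[
 |\pi(G_{i+1})|\le\int_{G_i}\bigl(|\nabla\chi_i|+|A|\bigr)\le C^{i+1}m_i .
\]
Apply Lemma~\ref{lem:sob} to $\chi_{i+1}$. Apply also the Michael--Simon inequality \cite{MS}, $\|\chi\|_{n/(n-1)}\le C\int(|\nabla\chi|+H\chi)$. Together they give
\[
 m_{i+2}\le C^{i+1}m_i^{n/(n-1)} .
\]
Hence $m_i\to0$ if $m_0$ is small enough.
\end{proof}

In particular, if $\int(1+H)g\to0$ locally along a sequence of pieces, then $g\to0$ locally uniformly.

\subsection{Pieces of small total mean curvature}

\begin{lemma}\label{lem:flat}
Let $N_j$ be pieces in $U$ with $\int_{N_j}H\to0$ locally. Then a subsequence converges in $C^1_{\rm loc}$, with finite multiplicity, to a locally finite disjoint union of relatively closed open subsets of hyperplanes.
\end{lemma}

\begin{proof}
Let $V$ be a weak limit of the images of the area measures under $(X,\nu)$. For test functions $\chi$ and test vector fields $Y$ we have $\int\chi(\nu)\dv_{N_j}Y\to0$. Disintegrating in $\nu$, we see that $V$ is locally a superposition of hyperplanes, each carrying its own normal.

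Suppose that $(X,\nu^0)$ and $(X,\nu^1)$ lie in the support of $V$, with $\nu^1\ne\pm\nu^0$. Slice with $E=\operatorname{span}(\nu^0,\nu^1)$. Let $\chi^a$ be a bump function of small support at $(X,\nu^a)$. By \eqref{BV}, the fiber integrals of $\chi^a\tau^\flat$ are bounded in $BV$, so a subsequence converges almost everywhere. By the structure of $V$, both limits are positive almost everywhere near $\pi(X)$. Along a further subsequence, the integral of $|\nabla\nu|$ over almost every fiber tends to zero locally. Thus some fiber contains two curves that pass close to $X$ and cross a fixed disc, with normals staying close to $\nu^0$ and $\nu^1$. These curves intersect, which contradicts embeddedness.

Hence the normals over a point of the support lie on one line. Apply Proposition~\ref{prop:tilt} in a small ball, with this line as $\mathcal K$. It shows that $N_j$ is a union of boundedly many disjoint graphs of small slope. Away from the support, the choice $\mathcal K=\{0\}$ shows that $N_j$ is eventually empty. The limits of the graphs are affine, since $\int|A|\to0$, and they are equal or disjoint. Another use of Proposition~\ref{prop:tilt} gives $C^1$ convergence.
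\end{proof}

By scaling and contradiction, there is $\eps_0=\eps_0(n)>0$ such that every piece in $B_r$, $r\le1$, satisfies
\begin{equation}\label{epsreg}
 \int_NH\le\eps_0r^{n-1}\quad\Longrightarrow\quad
 |\nu\cdot e|\ge\tfrac12\ \text{ on }N\cap B_{\eps_0r}\text{ for some unit }e .
\end{equation}

\section{The singular set}\label{sec:sing}

Throughout this section, $M_j$ is a sequence of graphs of solutions $u_j$ with $c=1$ over a fixed domain $D\subset\R^n$. All statements are local in $D\times\R$. By Lemma~\ref{lem:mass}, we may assume that
\[
 H\,d\HH^n|_{M_j}\rightharpoonup\mm,\qquad
 T\,d\HH^n|_{M_j}\rightharpoonup\mathfrak T,\qquad \mm(B_r)\le Cr^{n-1}.
\]
Let $Z$ be the set of points at which $\mm$ has positive upper $(n-1)$-density.

\begin{lemma}\label{lem:Z}
The set $Z$ is closed. If $X\in Z$, then $\mm(\overline B_r(X))\ge\eps_0r^{n-1}$ whenever $r\le1$ and $\overline B_r(X)\subset D\times\R$. Moreover, there are $X_j\in M_j$ with $X_j\to X$ and $H(X_j)\to\infty$. Outside $Z$, a subsequence converges smoothly, with multiplicity one, to an embedded hypersurface $\Sigma$.
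\end{lemma}

\begin{proof}
If the lower bound fails for one $r$, then \eqref{epsreg} and Theorem~\ref{thm:QY} bound the curvature near $X$. A curvature bound along any subsequence gives $\mm(B_s)\le Cs^n$ near $X$, so a neighborhood of $X$ misses $Z$. This proves the first three claims. Smooth convergence follows from the Evans--Krylov theorem.

Suppose that the limits of two adjacent sheets touch. Their normals cannot point away from each other, because $H>0$ on both. If the normals point toward each other, apply \eqref{div1} to the region $G$ between the sheets in a ball of radius $r$. The sign is negative, and $|G|\le Cr^{n+2}$ for large $j$. This gives $r^n\le Cr^{n+1}$, which is false for small $r$.
\end{proof}

\subsection{Exclusion of edges}

We use the following theorem of Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite[Theorem 1.5 and Section 3]{ADHR}. Suppose that the divergence of a matrix-valued measure is a measure, and that its polar has rank at least $l$ almost everywhere. Then its part of positive upper $l$-density is $l$-rectifiable.

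By \eqref{ident}, $\dv\mathfrak T$ is a measure of mass $O(r^n)$ on balls of radius $r$. By \eqref{proj}, the polar of $\mathfrak T$ has rank at least $n-1$. Hence $Z$ is $(n-1)$-rectifiable. At $\HH^{n-1}$-almost every $X_0\in Z$, the blow-ups of $\mathfrak T$ converge to $\Theta\,\HH^{n-1}|_P$, where $P$ is the tangent plane and $\Theta\ne0$ is a constant matrix. This limit is divergence-free, so $\Theta$ vanishes on $E=P^\perp$. We call such points \emph{generic}.

\begin{lemma}\label{lem:cusp}
Let $X_0\in Z$ be generic. There are $\rho>0$ and a nonempty open set of orthonormal coordinate systems $(\xi,y,z)\in\R^{n-1}\times\R\times\R$ with the following properties. The plane $P$ has slope less than $1/2$ over the $\xi$-space. Over the cone
\[
 \mathcal V(X_0)=\{|\xi-\xi(X_0)|<y-y(X_0)<\rho\},
\]
the hypersurface $\Sigma$ contains two graphs $z=f^\pm$, on which $\pm\nu_z>0$ and $|Df^\pm|\le1/2$, and
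\[
 0\le f^+-f^-=o\bigl(y-y(X_0)\bigr).
\]
\end{lemma}

\begin{proof}
Let $X_0=0$ and $\mathcal C_r=\{|X_P|<r,\ |X_E|<r\}$. Take $X_j\to0$ with $H(X_j)\to\infty$. Let $N_j(r)$ be the component of $M_j\cap\mathcal C_r$ containing $X_j$.

Let $r_i\to0$, and let $j_i\to\infty$ sufficiently fast. On $\widetilde M_i=r_i^{-1}M_{j_i}$, the measure $H\,d\HH^n$ converges to a positive multiple of $\HH^{n-1}|_P$, and
\begin{equation}\label{TE}
 \int T:\Pi_E\to0\quad\text{locally.}
\end{equation}

\emph{Step 1: the tilt tends to zero.} Apply Lemma~\ref{lem:flat} outside $P$. The limit has finitely many components by the area bound. The area of $\widetilde M_i$ within distance $s$ of $P$ is locally $O(s)$. So the second estimate of Lemma~\ref{lem:mass} shows that the closure of the limit contains $P$. Thus one component is a half-hyperplane bounded by $P$. The others are disjoint from it, and hence parallel to $P$. Together with \eqref{proj} and \eqref{TE}, this gives $\int(1+H)|\nu_P|\to0$ locally. Proposition~\ref{prop:tilt} with $\mathcal K=E$ yields $\nu_P\to0$ locally uniformly.

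\emph{Step 2: the fibers.} Put $\widetilde N_i=r_i^{-1}N_{j_i}(2r_i)$. Away from $P$, it consists of sheets converging to half-hyperplanes bounded by $P$. By Step 1 it is a bundle over a ball in $P$, whose fiber is a circle or an arc. For a unit tangent vector $e\in E$ we have $H=T(e,e)+A(e,e)$. Hence \eqref{TE} gives
\begin{equation}\label{turn}
 \int_{\widetilde N_i}H\chi=\int dx'\int_{\rm fiber}\chi\,d\theta+o(1)
\end{equation}
for bounded $\chi$. If the fiber were a circle, the area of $\widetilde N_i$ would tend to zero while each fiber turned by $\pm2\pi$. This contradicts Lemma~\ref{lem:mass} and \eqref{turn}. So the fiber is an arc, and there are exactly two sheets.

Let $\alpha\in[0,2\pi]$ be the limiting angle between the sheets, measured on the side opposite to $\nu$. By the theorem of turning tangents, each fiber turns by $\pi-\alpha+o(1)$. Since $H>0$, \eqref{turn} gives $\alpha\le\pi$. Let $\mathcal K\subset E$ be the convex cone over the arc of length $\pi-\alpha$ from the initial to the final limiting normal. Up to $o(1)$, $g=\operatorname{dist}(\nu,\mathcal K)$ is a function of $\theta$ that vanishes on this arc. Its integral against $d\theta$ depends only on the endpoint values of $\theta$, so it tends to zero. Hence $\int_{\widetilde N_i}(1+H)g\to0$. By Proposition~\ref{prop:tilt}, the Gauss image of $\widetilde N_i\cap\mathcal C_1=r_i^{-1}N_{j_i}(r_i)$ converges to the arc.

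We may take $j_i$ so large that $H(X_{j_i})$ exceeds the constant $C(n,1,r_i/2,1/i)$ of Theorem~\ref{thm:QY}. Then the arc cannot lie in an open hemisphere. Therefore $\alpha=0$.

\emph{Step 3: the two graphs.} Since the sequence $r_i$ was arbitrary, we have proved the following. Given $\eps>0$, for all small $r$ and all $j\ge j(r)$, there is a half-hyperplane bounded by $P$ such that:
\begin{itemize}
\item the part of $r^{-1}N_j(r)$ in $\{|X_E|>\eps\}$ consists of two sheets that are $\eps$-close to it in $C^1$, with normals pointing away from each other;
\item the Gauss image of $N_j(r)$ is within Hausdorff distance $\eps$ of the half circle of its outer normals along $P$.
\end{itemize}
Fix small $\eps$ and $r$. The Gauss images decrease with the radius. So the half-hyperplanes for the radii $2^{-k}r$ make angles at most $C\eps$ with the one for $r$. Along a subsequence, the latter converges to $\{z=0,\ y\ge0\}$ in suitable coordinates.

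The sheets for consecutive radii overlap. As $j\to\infty$, they give two graphs over $\mathcal V(0)$ with $\rho=r/8$, in these and all nearby coordinates. The graphs avoid $Z$, because the density bound of Lemma~\ref{lem:Z} forces $|X_E|=o(|X|)$ on $Z$. The first property, used with arbitrarily small $\eps$, gives $f^+-f^-=o(y)$.
\end{proof}

\begin{proposition}\label{prop:null}
$\HH^{n-1}(Z)=0$. In particular, $\mm=H\,d\HH^n|_\Sigma$.
\end{proposition}

\begin{proof}
Suppose not. In Lemma~\ref{lem:cusp}, choose the coordinates, the number $\rho$, and a point of $\mathcal V(X_0)$ from countable dense sets. Over this point, $\Sigma$ has only countably many transversal sheets. So there is a set $Z'$ of generic points, of positive outer measure, for which all these choices and the two sheets agree. Since $Z$ is rectifiable, we may assume that $Z'$ has diameter less than $\rho/100$ and lies on a Lipschitz graph of slope at most $1/2$ over the $\xi$-space.

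The cones are convex and have a common point. Hence the functions $f^\pm$ fit together on their union. Put one point of $Z'$ at the origin. The union contains the Lipschitz domain
\[
 \mathcal D=\{|\xi|<\rho/8,\ h(\xi)<y<\rho/2\},\qquad
 h(\xi)=\inf_{X\in Z'}\bigl(y(X)+|\xi-\xi(X)|\bigr).
\]
The set $Z'$ projects to a subset of the graph of $h$ of positive outer measure.

For a graph $f$ with downward normal, $|A|\le H$ implies
\[
 \Delta f\ge\sqrt{1+|Df|^2}\,(1-|Df|^2)H,
\]
where $\Delta$ is the Euclidean Laplacian. Thus $w=f^+-f^-$ is strictly superharmonic and positive in $\mathcal D$. Near the boundary it dominates a positive multiple of a Green function $G$ of $\mathcal D$. By Dahlberg's theorem \cite{Dah}, harmonic measure and surface measure on a Lipschitz domain are mutually absolutely continuous, and
\[
 \liminf_{s\downarrow0}\frac{G(\xi,h(\xi)+s)}s>0\quad\text{for almost every }\xi .
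\]
This contradicts $w(\xi,h(\xi)+s)=o(s)$ on the projection of $Z'$.
\end{proof}

\subsection{The integral Pogorelov estimate}

The smallness of $Z$ provides cutoff functions that are subsolutions.

\begin{lemma}\label{lem:cap}
Let $S\subset Z$ be nonempty and relatively closed in an open set $U$. There are a ball $B\Subset U$, centered at a point $X_0\in S$, and a polynomial $\eta$ such that
\[
 \eta(X_0)>0,\qquad \eta<0\ \text{ on }S\cap\partial B,
\]
and $\Delta_T\eta\ge H$ in $B$ on every hypersurface satisfying \eqref{eq} with $c=1$.
\end{lemma}

\begin{proof}
Intersect $S$ with a small closed ball centered on $S$, and let $Y$ range over a much smaller concentric ball. The function
\[
 \varphi(Y)=\max_{X\in S}\bigl(X\cdot Y-|X|^2/2\bigr)
\]
is convex, and its gradient is the nearest point of $S$. By Alexandrov's theorem it is twice differentiable almost everywhere. Since $\HH^{n-1}(S)=0$, the coarea formula shows that $D^2\varphi$ has rank at most $n-2$ almost everywhere.

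Fix such a point $Y$. Put $X_0=D\varphi(Y)$, and choose a three-plane $F\subset\ker D^2\varphi(Y)$. If $X_0+\xi\in S$ and $\xi'\in F$, then the expansion of $\varphi(Y+\xi')$ gives
\[
 \xi\cdot(Y-X_0)-|\xi|^2/2+\xi\cdot\xi'\le o(|\xi'|^2).
\]
Take $\xi'=4n\xi_F$. It follows that
\[
 \eta_0(X_0+\xi)=\xi\cdot(Y-X_0)-|\xi|^2+4n|\xi_F|^2
\]
is negative on $S\setminus\{X_0\}$ near $X_0$. By \eqref{proj}, $T:D^2\eta_0\ge2H$. Also $2|D\eta_0|\le1\le H$ near $X_0$. Add a small positive constant to $\eta_0$.
\end{proof}

\begin{proposition}\label{prop:Lp}
The integrals $\int_{M_j}H^{3+2/n}$ are locally uniformly bounded, and $\HH^{n-3}(Z)=0$.
\end{proposition}

\begin{proof}
Put $q=1+1/n$ and $p=2q+1$. Let $S\subset Z$ be the closed set of points having no neighborhood on which $\int_{M_j}H^p$ is bounded. Suppose that $S\ne\emptyset$, and take $B$, $X_0$, $\eta$ from Lemma~\ref{lem:cap}. Let $\zeta\ge0$ be a cutoff in $B$ that equals one on a neighborhood $U'$ of $S\cap B\cap\{\eta\ge0\}$. Set
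\[
 \psi=\zeta\eta_+,\qquad \phi=H^q\psi^\beta,\qquad \xi=\beta\nabla\log\psi,\qquad \ell=q\nabla b+\xi .
\]
On $M_j$, add $1/q$ times the identity
\[
 0=\int\dv(\phi^2T\xi)=\int\phi^2\Bigl[2\langle\ell,\xi\rangle_T-\frac{|\xi|_T^2}\beta+\beta\frac{\Delta_T\psi}\psi\Bigr]
\]
to \eqref{master}. By Lemma~\ref{lem:kato},
\[
 \int\phi^2\Bigl[\eps Q+\frac\beta q\frac{\Delta_T\psi}\psi+\sum_iT_i\,\mathcal F_i(b_i,\xi_i)\Bigr]\le0 .
\]
Here $\mathcal F_i$ is a quadratic form which, as $\eps\to0$ and $\beta\to\infty$, tends to
\[
 \bigl(k_n(t_i)-1\bigr)b_i^2+\Bigl(\frac2q-1\Bigr)(qb_i+\xi_i)^2 .
\]
This limit is uniformly positive definite when $t_i\ge-1/4$. In all cases its coefficient of $b_i^2$ is $k_n(t_i)-(q-1)^2\ge3/n$. Fix $\eps$ small and $\beta\ge q+2$ large, so that $\mathcal F_i\ge0$ when $t_i\ge-1/4$, and $\mathcal F_i\ge-C\psi^{-2}$ otherwise.

At a point where some $t_i<-1/4$, we have $Q\ge H^3/16$. There $\eps Q-CH\psi^{-2}$ is nonnegative unless $H\psi\le C$, and in that case $\phi^2H\psi^{-2}\le C$. Consequently
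\[
 \int H^{2q}\psi^{2\beta-1}\Delta_T\psi\le C .
\]
On $\{\psi>0\}$ we have $\Delta_T\psi\ge H$ in $U'$ and $\Delta_T\psi\ge-CH$ elsewhere. The compact set $\operatorname{spt}\psi\setminus U'$ misses $S$. Hence $\int H^p\psi^{2\beta-1}\le C$, which contradicts $X_0\in S$.

By H\"older's inequality and Lemma~\ref{lem:Z}, a weak limit of the measures $H^pd\HH^n$ has mass at least $C^{-1}r^{n-p}$ on small balls centered on $Z$. Since $p>3$, $\HH^{n-3}(Z)=0$.
\end{proof}

\subsection{Singular points are vertical}

\begin{proposition}\label{prop:vert}
Every point of $Z$ has a neighborhood in which $v\equiv0$ on $\Sigma$.
\end{proposition}

\begin{proof}
By the strong maximum principle, $\Sigma^+=\{v>0\}$ is a union of components of $\Sigma$. Let $S\subset Z$ be the set of limits of sequences in $\Sigma^+$ along which $v\to0$. We first show that $S$ is empty.

Otherwise take $B$, $X_0$, $\eta$ from Lemma~\ref{lem:cap}. For small $\delta>0$, the bounded function $h=(\delta\eta-v)_+$ on $\Sigma^+\cap B$ vanishes near $\partial B$, and $\Delta_Th\ge\delta H$ where $h>0$. Hence
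\[
 \delta\int Hh\zeta^2\le C\int H|\nabla\zeta|^2
\]
for every $\zeta$ vanishing near $Z$. Since $\HH^{n-3}(Z)=0$ and $\mm(B_r)\le Cr^{n-1}$, we can let $\zeta\to1$ while the right side tends to zero. Thus $v\ge\delta\eta$, which contradicts $X_0\in S$.

Now suppose that $0\in Z$ lies in the closure of $\Sigma^+$. We have just shown that $\Sigma^+$ has bounded slope in a ball $B_\rho$. Let $Z_0\subset\R^n$ be the vertical projection of $Z\cap\overline B_\rho$. It is compact and $\HH^{n-1}$-null. So any two points of $\{|x|<s\}\setminus Z_0$ are joined within this set by two segments. If $s$ is small, such paths lift to $\Sigma^+\cap B_\rho$, starting from a point close to $0$. Thus $\Sigma^+$ has a point over every $x\notin Z_0$ with $|x|<s$.

Since the $M_j$ are graphs, $Du_j$ is uniformly bounded near each such $x$. It follows that $\Sigma$ has no vertical component in $B_s$. Therefore the set $S'\subset B_s$ of limits of points $X_j\in M_j$ with $v(X_j)\to0$ along a subsequence is contained in $Z$. If $S'$ were nonempty, Lemma~\ref{lem:cap} and the maximum principle on $M_j\cap B$ would give $v\ge\delta\eta$ for large $j$, a contradiction. So $v$ is bounded below on $M_j$ near $0$, and Theorem~\ref{thm:QY} gives $0\notin Z$.
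\end{proof}

\section{The Simons-type inequality and the interior estimate}\label{sec:simons}

\subsection{The algebraic inequality}

\begin{lemma}\label{lem:alg}
Let $t\in\R^7$ satisfy $\sum t_i=1$ and $\sum t_i^2\le1$, and put $\widehat Q=\sum(1-t_i)t_i^2$. Let $\alpha,\beta\in\R^7$ and $\rho,w\in\R$, with $|\alpha|^2+w^2\le1$. Then
\[
\begin{aligned}
 \mathcal E:={}&6+\widehat Q\Bigl(\frac{\rho^2}{12}-\frac54\rho w\Bigr)\\
 &+\sum_i(1-t_i)\Bigl[\frac{11k_7(t_i)-1}{12}\beta_i^2+\frac{26+15t_i}{12}\alpha_i\beta_i-5(1+t_i)\alpha_i^2\Bigr]\ge\frac16 .
\end{aligned}
\]
\end{lemma}

\begin{proof}
We have $-5/7\le t_i\le1$. Summing $(t_i+\frac57)(t_i-\frac27)^2\ge0$ gives $\widehat Q\le\frac87\sum t_i^2+\frac4{49}\le\frac{60}{49}$. Minimizing in $\rho$, we get
\[
 \widehat Q\Bigl(\frac{\rho^2}{12}-\frac54\rho w\Bigr)\ge-\frac{75}{16}\cdot\frac{60}{49}w^2\ge-\frac{35}6w^2 .
\]
For $-5/7\le t\le1$ we have $(1-t)(6+7t)\ge0$, and so
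\[
 11k_7(t)-1=\frac{84+46t-7t^2}{4-2t+7t^2}\ge\frac{3(26+15t)}{4-2t+7t^2}.
\]
Minimizing in $\beta_i$, we find that the $i$th summand is at least $-\alpha_i^2$ times
\[
 5(1-t^2)+\frac{(1-t)(26+15t)(4-2t+7t^2)}{144},\qquad t=t_i .
\]
Now $(1-t)(26+15t)\le29$ and $4-2t+7t^2\le\frac{41}{10}+17t^2$. So the fraction is at most $\frac56+5t^2$, and the whole expression is at most $\frac{35}6$. Hence $\mathcal E\ge6-\frac{35}6(|\alpha|^2+w^2)\ge\frac16$.
\end{proof}

\subsection{Completion of the interior estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By adding variables on which $u$ does not depend, we may assume that $n=8$. Suppose that there are solutions $u_j$ on $B_R$ with $u_j(0)=0$ and $H_j(0)\to\infty$. In the notation of Section~\ref{sec:sing}, $0\in Z$. By Proposition~\ref{prop:vert}, $\Sigma$ is vertical near $0$.

Write $X=(x,x_9)$. Choose a cutoff $\zeta=\zeta_1(x)\zeta_2(x_9)\ge0$, with both factors equal to one near zero. Let its support lie in $\{|x|<1/48\}$ and in the region where $\Sigma$ is vertical. For $0<\delta<1/48$, set
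\[
 Y=(x,0),\qquad r=(|x|^2+\delta^2)^{1/2},\qquad \lambda=\nabla\log\frac\zeta r,\qquad \Psi=H^2T+\frac54HTA .
\]
Apply \eqref{master} with $\phi=\zeta H/r$ and $\eps=1/12$, and add a divergence. This gives $\int_{M_j}\mathcal I\le0$, where
\[
 \mathcal I=\frac{\zeta^2H^2}{r^2}\Bigl[\frac{Q+11\mathcal B-|\nabla b|_T^2}{12}-\frac16\langle\lambda,\nabla b\rangle_T-|\lambda|_T^2\Bigr]
 +\dv\Bigl(\frac{\zeta^2}{r^4}\Psi Y\Bigr).
\]
Since $T$ and $TA$ are divergence-free,
\begin{equation}\label{divPsi}
\begin{aligned}
 r^4\dv(r^{-4}\Psi Y)={}&\Bigl(2H^2T+\frac54HTA\Bigr)(\nabla b,Y)-\frac4{r^2}\Psi(Y,Y)\\
 &+\Psi:DY-(Y\cdot\nu)\Bigl(2H^2+\frac54HQ\Bigr).
\end{aligned}
\end{equation}

We first pass to the limit. By Lemma~\ref{lem:kato}, $Q+11\mathcal B-|\nabla b|_T^2\ge Q+|\nabla b|_T^2$. All other terms of $\mathcal I$ are bounded by
\[
 C_\delta\bigl(\zeta H^{5/2}|\nabla b|_T+\zeta^2HQ+H^3\bigr).
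\]
As $Q\le2H^3$, Young's inequality gives $\mathcal I\ge-C_\delta H^3$. The constant is independent of $\delta$ where $|x|$ is bounded below. By Proposition~\ref{prop:Lp}, the measures $H^3d\HH^8$ do not concentrate on $Z$. Fatou's lemma therefore gives
\begin{equation}\label{limit}
 \int_\Sigma\mathcal I\le0 .
\end{equation}

On the support of $\zeta$, $\Sigma$ is locally the product of a seven-dimensional solution with a vertical interval. Let $e_1,\dots,e_7$ be a horizontal principal frame. Lemma~\ref{lem:kato} now applies with $n=7$, and $\Psi:DY=6H^3+\frac52H$. Put
\[
 \alpha_i=\frac{Y\cdot e_i}r,\qquad w=\frac{Y\cdot\nu}r,\qquad \beta_i=rb_i,\qquad \rho=rH .
\]
Near $x=0$ the vector $\nabla\zeta$ is vertical, so it enters $\mathcal I$ only through $|\lambda|_T^2$. There \eqref{divPsi} gives
\[
 \mathcal I\ge\frac{\zeta^2H^3}{r^4}(\mathcal E-2r)-\frac{H^3\zeta_2'^2}{r^2}.
\]
Use Lemma~\ref{lem:alg}, $r\le1/24$ and $\zeta_2'^2\le C\zeta_2$. Together with the earlier bound away from $x=0$, this yields
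\[
 \mathcal I\ge\frac{\zeta^2H^3}{24r^4}-CH^3
\]
on the support of $\zeta$, with $C$ independent of $\delta$. Letting $\delta\to0$ in \eqref{limit}, we conclude that
\[
 \int_\Sigma\frac{\zeta^2H^3}{|x|^4}<\infty .
\]

Apart from the vertical lines through $Z$, which form an $\HH^8$-null set, $\Sigma$ is invariant under vertical translations near $0$. Hence $\int_{\Sigma\cap B_s}H^3=o(s^5)$. By H\"older's inequality and the area bound,
\[
 \mm(B_s)\le Cs^{16/3}\,o(s^{5/3})=o(s^7).
\]
This contradicts $0\in Z$.
\end{proof}

\section{The Plateau problem and the optimal dimension}\label{sec:plateau}

\subsection{Existence}

We use the solvability of the Dirichlet problem, which goes back to Ivochkina \cite{Iv}, in the form given by \cite[Theorem 1.1]{JWYY}. On a smooth bounded uniformly convex domain of dimension at least three, let $\underline u$ be smooth and admissible with $\sigma_2\ge c$. Then \eqref{eq} has a $C^{1,1}$ solution with the boundary values of $\underline u$. It is smooth in the interior by the Evans--Krylov theorem.

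\begin{proof}[Proof of Theorem~\ref{thm:plateau}]
Choose a defining function $d$ of $D$ with $D^2d\ge I$. Choose $L\ge\sup|Dd|$ so large that each $p\in\partial D$ is the only point of $\overline D$ on the boundary of some ball $B_L(o)\supset D$. Set $c_0=L^{-2}$. Let $\varphi$ be a smooth function that is negative on $\Sigma_0$ and positive on $\partial D\setminus\overline{\Sigma_0}$.

As $a\to\infty$, the graph of $j\varphi+ad$ is convex and has $n$ principal curvatures at least $L^{-1}-o(1)$. So it is a subsolution, and there is a solution $u_j$ with boundary values $j\varphi$. By the pigeonhole principle, there are numbers $|s_j|\le\sqrt j$ such that
\[
 \bigl|\{|u_j-s_j|<j^{1/4}\}\bigr|\to0 .
\]
Since $n+1\le8$, Theorem~\ref{thm:main} and Lemma~\ref{lem:Z} apply after scaling. A subsequence of the graphs of $u_j-s_j$ converges smoothly in $D\times\R$, with multiplicity one. The integral of $v$ over any bounded range of heights tends to zero, so the limit is a cylinder $\Sigma\times\R$. Let $\Omega$ be the set of points of $D\setminus\Sigma$ at which $u_j-s_j\to-\infty$. Then $\Sigma=\partial\Omega\cap D$ satisfies \eqref{eq} for the outer normal.

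Let $p\in\partial D$. If $\varphi(p)<0$, there is an affine function $h$ with $h\ge\varphi$ on $\partial D$ and $h(p)<0$. Since $H>0$, we have $u_j\le jh$. So $\Omega$ contains all points of $D$ near $p$.

If $\varphi(p)>0$, put $h=\varphi(p)/2+a(|x-o|-L)$, with $a$ so large that $h\le\varphi$ on $\partial D$. For large $j$, the graph of $jh$ over $D$ is part of a convex cone with $\sigma_2>c$ away from its vertex. The maximum principle gives $u_j\ge jh$. So $\Omega$ contains no point near $p$. These two facts give the boundary conditions.
\end{proof}

\subsection{A singular solution in dimension eight}

Following the scheme of \cite{BDG}, we surround a cone by foliations of subsolutions and supersolutions.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
In $\R^9=\R^6\times\R^3$, write $(|x|,|y|)=r(\cos\varphi,\sin\varphi)$. Consider an $O(6)\times O(3)$-invariant hypersurface whose profile curve has tangent $(\cos\psi,\sin\psi)$ and normal $(\sin\psi,-\cos\psi)$. Put
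\[
 a=\frac{\sin\psi}{r\cos\varphi},\qquad w=\cot\psi\cot\varphi .
\]
The principal curvatures are $a$ (five times), $-aw$ (twice), and the curvature $k$ of the profile. Thus
\begin{equation}\label{sym}
 \sigma_2=ka(5-2w)+a^2(10-10w+w^2).
\end{equation}
Let $w_0=5-\sqrt{15}$ and $\cot^2\varphi_0=w_0$. The cone $\{\varphi=\varphi_0\}$ has $\sigma_2=0$ and $H>0$.

\emph{Step 1: a singular solution.} Near the cone, $\sigma_2=c$ is the system
\[
 r\varphi_r=\tan(\psi-\varphi),\qquad r\psi_r=\frac{rk}{\cos(\psi-\varphi)},
\]
where \eqref{sym} expresses $rk$ as a smooth function of $(\varphi,\psi,cr^2)$. Regard $cr^2$ as a third unknown. At the equilibrium $(\varphi_0,\varphi_0,0)$, the linearization in $(\varphi,\psi)$ is $\left(\begin{smallmatrix}-1&1\\-6&-6\end{smallmatrix}\right)$, with eigenvalues $-3$ and $-4$. The third eigenvalue is $2$. The unstable manifold gives a solution $\varphi=f(cr^2)$, with $f$ smooth and $f(0)=\varphi_0$. For small $c$ it defines a hypersurface $\Sigma_c$ in the closed unit ball, singular at the origin.

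\emph{Step 2: barriers for the cone.} Define a dilation-invariant foliation of $\R^9\setminus\{0\}$ by prescribing
\[
 w=\frac{3w_0}{5-2w_0\tan^2\varphi}
\]
from $\varphi=0$ until $w=3$. Continue $w$ smoothly as a nondecreasing function that is constant near $\pi/2$. The normal is proportional to $(x,-wy)$, so the foliation is smooth on the axes. The cone is a leaf. On each side of it, the leaves are radial graphs that are dilates of one another.

For $w\le3$, put $s=w/w_0\ge3/5$ and $z=w\tan^2\varphi=(5s-3)/2$. Differentiating $\cot\psi=w\tan\varphi$ along a leaf gives
\[
 \frac ka=\frac{10s-3}3\cdot\frac{w(z-1)}{1+wz}.
\]
Substituting in \eqref{sym}, and using $w_0^2=10w_0-10$, we obtain
\[
 \frac{\sigma_2}{a^2}=\frac{w_0(1-s)\,p(s)}{6(1+wz)},
\]
where
\[
\begin{aligned}
 p(s)&=(150-50w_0)s^3-(190-60w_0)s^2-(15+6w_0)s+60-6w_0\\
 &\ge93s^3-123s^2-22s+53 .
\end{aligned}
\]
With $s=1+h$ and $h\ge-2/5$, the last polynomial equals
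\[
 1+11h+156h^2+93h^3\ge1+11h+118h^2>0 .
\]
Hence the leaves are strictly admissible for $\varphi<\varphi_0$, and $\sigma_2$ has a simple zero at $\varphi_0$. For $\varphi>\varphi_0$ their curvatures lie outside $\overline\Gamma_2$. Indeed, $\sigma_2<0$ while $w\le3$, and $T$ has the negative eigenvalue $a(5-2w)$ when $w\ge3$.

\emph{Step 3: barriers for $\Sigma_c$.} Let $\chi\in C_c^\infty(0,\pi/2)$ equal one near $\varphi_0$. Move the foliation by the map
\[
 (r,\varphi)\mapsto\bigl(r,\ \varphi+(f(cr^2)-\varphi_0)\chi(\varphi)\bigr),
\]
which takes the cone to $\Sigma_c$. On the new leaves, $r^2(\sigma_2-c)$ is a smooth function of $(\varphi,cr^2)$ that vanishes identically at $\varphi=\varphi_0$. The zero in Step 2 is simple. So for small $c$, the leaves in the unit ball are admissible with $\sigma_2>c$ on the side $\varphi<\varphi_0$. On the other side they are nowhere admissible with $\sigma_2\ge c$.

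Label the leaves by their signed dilation parameter $F$. Then $F$ is continuous, vanishes exactly on $\Sigma_c$, and increases along the normal. Outside $\Sigma_c$ it is smooth and has no critical points.

\emph{Step 4: conclusion.} Let $\Sigma_0=\{F<0\}\cap\partial B_1$, and suppose that $\Omega$ is as in Theorem~\ref{thm:plateau}. A positive maximum of $F$ on $\overline\Omega$ would be attained on $\Sigma$. There a leaf with $\sigma_2>c$ would touch $\Omega$ from outside, which is impossible. At a negative minimum of $F$ on $\overline{B_1\setminus\Omega}$, a leaf would touch $\Sigma$ from inside, so it would be admissible with $\sigma_2\ge c$. This is also impossible. Hence $\Omega=\{F<0\}\cap B_1$, whose boundary is singular. This holds for every small $c$, and proves the first assertion.

If \eqref{main} held in dimension nine for every radius, the proof of Theorem~\ref{thm:plateau} would apply with $n=8$. So it fails for some radius, and hence for all smaller ones. Adding variables gives the same conclusion for every $n\ge9$.
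\end{proof}

\end{document}
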